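\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}\newcommand{\fm}{\mathfrak m}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\im}{\operatorname{Im}}\newcommand{\re}{\operatorname{Re}}
\newcommand{\Tr}{\operatorname{Tr}}\newcommand{\supp}{\operatorname{supp}}
\newcommand{\spec}{\operatorname{spec}}\newcommand{\diag}{\operatorname{diag}}
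\newcommand{\ii}{\mathrm i}\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Cusp universality for the free addition of real symmetric matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $A+OBO^T$, where $A$ and $B$ are deterministic real symmetric matrices and $O$ is Haar distributed on the orthogonal group. We prove that the eigenvalue statistics at a cusp of the limiting free additive convolution are universal and agree with those of a critically deformed GOE matrix. The result holds throughout the critical window, in the form of a coupling of individual eigenvalues with a polynomially small error. It applies in particular to every interior zero of the density of the free convolution of two multi-cut measures of Jacobi type.
\end{abstract}
\maketitle

\section{Introduction}

The free additive convolution $\mu\boxplus\nu$ describes the spectrum of the sum of two large matrices whose eigenvectors are in general position. If the spectral distributions of the $N\times N$ matrices $A$ and $B$ converge to $\mu$ and $\nu$, and if $O$ is Haar distributed on the orthogonal group, then the spectral distribution of
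\[
H=A+OBO^T
\]
converges to $\mu\boxplus\nu$. This goes back to Voiculescu \cite{Voi91}, who treated the unitary group. The Cauchy--Stieltjes transform of $\mu\boxplus\nu$ is obtained from those of $\mu$ and $\nu$ by analytic subordination \cite{Voi93,Bia,BB}.

The shape of the density is well understood for measures of Jacobi type. Bao, Erd\H{o}s and Schnelli \cite{BESsupp} proved square root decay at the edges in the one-cut case. Building on \cite{MS}, Moreillon \cite{Mor} showed that in the multi-cut case only one further singularity occurs, the cubic root cusp. His proof rests on two facts. The subordination functions stay away from the supports of $\mu$ and $\nu$. Moreover, when the first two derivatives of their local inverse vanish, the Cauchy--Schwarz inequality gives the third one a sign. The spectrum thus has three regimes: bulk, edge and cusp.

The local eigenvalue statistics of $H$ are known in the first two. Optimal local laws in the bulk and at regular edges were proved in \cite{BESbulk,BESedge}. Che and Landon \cite{CL} established bulk universality, and Ji and Park \cite{JP} obtained the Tracy--Widom law for the largest eigenvalue; see also \cite{Ahn}. At a cusp, the deformed GUE gives rise to the Pearcey process \cite{BH,TW,CP}. Universality for Wigner-type matrices was proved by Erd\H{o}s, Kr\"uger and Schr\"oder \cite{EKS} in the complex case. The real case, where the contour integral formulas are not available, was settled by Cipolloni, Erd\H{o}s, Kr\"uger and Schr\"oder \cite{CEKS} through an analysis of Dyson Brownian motion. These results require a component of order one with independent entries, which $H$ does not have. To our knowledge, the cusp statistics of $A+OBO^T$ have remained open.

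In Theorem \ref{thm:main} we show that they are those of the real symmetric reference ensembles of \cite{CEKS}. The theorem covers exact cusps as well as small gaps and small minima in the critical window. Corollary \ref{cor:jacobi} specializes it to the measures of \cite{Mor}.

We use the Cauchy--Schwarz inequality of \cite{Mor} as a large deviation estimate. The positive coefficient that rules out singularities of higher order turns out to be the cost for an eigenvector to take an atypical profile. Convexity on the hyperbolic plane makes this local estimate global. The outcome is Proposition \ref{prop:stab}: a diagonal perturbation that is small in the Hilbert--Schmidt norm, and that nearly preserves two moments, moves the eigenvalues at the cusp by less than their spacing. We apply this twice. The first application creates a small Gaussian component in $H$. The second shows that a matrix with such a component forgets its initial spectrum, and it replaces the relaxation analysis of Dyson Brownian motion.

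Several ingredients come from earlier work. Absorbing most of a Gaussian perturbation into the Haar measure is the idea of \cite{CL}. Controlling eigenvalue velocities by the equidistribution of eigenvectors appears in the mean-field reduction of \cite{BEYY}. Lemma \ref{lem:convex} is an instance of Kempf--Ness convexity \cite{KN}. Expected characteristic polynomials of $H$ are the subject of \cite{MSS}, and a different variational formula for the logarithmic potential of $\mu\boxplus\nu$ is given in \cite{AJ}. Our argument needs the eigenvalues of one of the two matrices not to cluster, so it does not cover the case where both have macroscopic multiplicities.

\textit{Organization of the paper:} Section \ref{sec:results} contains the results. In Section \ref{sec:prelim} we recall subordination and put the cusp in normal form. Section \ref{sec:det} bounds a positive and a negative moment of the characteristic polynomial. Section \ref{sec:stab} proves the stability of the eigenvalues, and Section \ref{sec:gauss} treats matrices with a Gaussian component. The main theorems are proved in Section \ref{sec:proofs}.

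\textit{Notation:} We write $\av M=N^{-1}\Tr M$, $\|M\|_p=\av{|M|^p}^{1/p}$, and $\|M\|$ for the operator norm. The spectral distribution of $A$ is $\mu_A$, and $m_\mu(z)=\int(x-z)^{-1}\mu(dx)$. A GOE matrix $G$ has off-diagonal entries of variance $1/N$ and diagonal entries of variance $2/N$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(N^{-k})$ for every $k$. The positive constants $c,C$ do not depend on $N$, which is always assumed to be large. We set $\gamma_-=\max(-\gamma,0)$.

\section{Statement of results}\label{sec:results}

\subsection{Cusps of the free additive convolution}
We label the subordination functions so that $m_{\mu\boxplus\nu}=m_\mu\circ\omega_\mu=m_\nu\circ\omega_\nu$.

\begin{assumption}\label{ass:cusp}
The probability measures $\mu$ and $\nu$ have compact supports, with at least three and at least two points respectively. The point $E_0$ lies in the interior of $\supp(\mu\boxplus\nu)$. As $z\to E_0$ in $\C^+$, the functions $\omega_\mu(z)$ and $\omega_\nu(z)$ converge to points of $\R\cup\{\infty\}$ outside $\supp\mu$ and $\supp\nu$ respectively.
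\end{assumption}

\begin{remark}\label{rem:jacobi}
(1.) A measure is of \emph{Jacobi type} if it is absolutely continuous and supported on finitely many disjoint intervals $[e_-,e_+]$, on each of which its density is comparable to $(x-e_-)^{s_-}(e_+-x)^{s_+}$ with $s_\pm\in(-1,1)$. For two such measures, the subordination functions extend continuously to $\R$, possibly with the value $\infty$, and stay at positive distance from the respective supports; see \cite{MS} and \cite[Section 6]{Mor}. They are real or infinite wherever the density vanishes. Hence every zero of the density in the interior of the support satisfies Assumption \ref{ass:cusp}.
(2.) A basic example is $E_0=0$ with symmetric $\mu,\nu$ such that $0\notin\supp\mu$ and $\int x^{-2}d\mu\int x^2d\nu=1$. In this case $\omega_\nu(0)=\infty$.
\end{remark}

\begin{assumption}\label{ass:mat}
The real symmetric matrices $A=A_N$ and $B=B_N$ satisfy $\mu_A\to\mu$ and $\mu_B\to\nu$ weakly. Their spectra eventually lie in any given neighborhoods of $\supp\mu$ and $\supp\nu$. For some $\delta\in(0,1/5]$, the eigenvalues $a_i$ of $A$ satisfy
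\begin{equation}\label{spread}
\#\{(i,j):|a_i-a_j|\le N^{-1/8}\}\le N^{2-\delta}.
\end{equation}
\end{assumption}

The following coordinates treat finite and infinite values of the subordination functions alike. A \emph{frame} is a pair of real affine functions $\ell_1,\ell_2$ with Wronskian $\ell_1\ell_2'-\ell_1'\ell_2=1$. We put $\phi=\ell_2/\ell_1$, so that $\phi'=\ell_1^{-2}$. Given a frame and an energy $E$, we set
\begin{gather*}
Y=E-B,\qquad \fa=\frac{\ell_2(A)}{\ell_1(A)},\qquad \fb=\frac{\ell_1(Y)}{\ell_2(Y)},\qquad \alpha_k=\av{\fa^k},\qquad\beta_k=\av{\fb^k},\\
\gamma=1-\alpha_2,\qquad \chi=\alpha_3+\beta_3,\qquad K=\alpha_4+\beta_4-2-2\beta_3^2,\\
\varpi=\av{\ell_1(A)^{-2}},\qquad m_0=\av{\ell_1'\,\ell_1(A)^{-1}},\qquad \fc=\varpi K^{-1/4}.
\end{gather*}
The same definitions apply to $\mu,\nu$, with integrals in place of traces.

\begin{proposition}\label{prop:normal}
Let Assumptions \ref{ass:cusp} and \ref{ass:mat} hold.
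\begin{enumerate}
\item There is a frame with $\ell_1\ne0$ on $\supp\mu$ and $\ell_2\ne0$ on $E_0-\supp\nu$ for which $(\mu,\nu,E_0)$ has $\alpha_1=\beta_1=\gamma=\chi=0$, $\beta_2=1$ and $K>0$. If $\fc_0$ is the corresponding value of $\fc$, the density of $\mu\boxplus\nu$ is asymptotic to $\frac{\sqrt3}{2\pi}\fc_0^{4/3}|x-E_0|^{1/3}$ as $x\to E_0$.
\item There are energies $E_N\to E_0$, and frames converging to the one in (1), for which $(A,B,E_N)$ has $\alpha_1=\beta_1=\chi=0$ and $\beta_2=1$. Denote the remaining quantities by $\gamma_N,K_N,\fc_N$. Then $E_N-E_0$, $\gamma_N$ and $\fc_N-\fc_0$ are $O(W_1(\mu_A,\mu)+W_1(\mu_B,\nu))$, where $W_1$ is the Wasserstein distance.
\end{enumerate}
\end{proposition}

We define the \emph{cusp parameter} and the rescaled spectrum by
\[
\tau_N=\gamma_N\sqrt{N/K_N},\qquad \Pi_N=\fc_NN^{3/4}\big(\spec H-E_N\big).
\]
In view of \eqref{cubic} below, $\tau_N>0$ corresponds to a small gap of $\mu_A\boxplus\mu_B$ and $\tau_N<0$ to a small positive minimum of its density.

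\subsection{Eigenvalue statistics at a cusp}
For even $N$, let $\Sigma$ be the diagonal matrix with $N/2$ entries equal to $1$ and $N/2$ entries equal to $-1$. For $\tau\in\R$ set
\[
\Pi^G_{N,\tau}=N^{3/4}\spec\Big(\Sigma+\sqrt{1-\tau N^{-1/2}}\,G\Big).
\]
Two finite multisets in $\R$, with counting functions $\mathcal N$ and $\mathcal N'$, are \emph{$h$-close} if for some integer $k$
\[
\mathcal N(x-h)\le\mathcal N'(x)+k\le\mathcal N(x+h)\qquad\text{for all }|x|\le1/h .
\]
Thus, after a shift of indices, their ordered points in a long window differ by at most $h$. For random multisets we write $\Pi\approx\Pi'$ if, for some $c>0$, they can be coupled so as to be $N^{-c}$-close w.o.p. This relation is symmetric and transitive.

\begin{theorem}\label{thm:gauss}
For every $\tau\in\R$, the point process $\Pi^G_{N,\tau}$ converges in distribution, in the vague topology, to a point process $\mathcal P_\tau$.
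\end{theorem}

\begin{theorem}\label{thm:main}
Let Assumptions \ref{ass:cusp} and \ref{ass:mat} hold and let $\tau_N$ be bounded. Let $\tau$, which may depend on $N$, satisfy $|\tau-\tau_N|\le N^{-\delta}$, and let $N_1\in[N,2N]$ be even. Then
\[
\Pi_N\approx\Pi^G_{N_1,\tau}.
\]
In particular, if $\tau$ is fixed, then $\Pi_N$ converges in distribution to $\mathcal P_\tau$.
\end{theorem}

\begin{corollary}\label{cor:jacobi}
Let $\mu,\nu$ be of Jacobi type, and let $E_0$ be a zero of the density of $\mu\boxplus\nu$ in the interior of its support. Suppose that the spectra of $A$ and $B$ eventually lie in any neighborhoods of $\supp\mu$ and $\supp\nu$, and that $W_1(\mu_A,\mu)+W_1(\mu_B,\nu)=o(N^{-3/4})$. Then $\fc_0N^{3/4}(\spec H-E_0)$ converges in distribution to $\mathcal P_0$.
\end{corollary}

\begin{remark}
(1.) The limiting statistics of these Gaussian ensembles were constructed in \cite{CEKS}, where they are shown to govern the cusps of real symmetric Wigner-type matrices. We claim no novelty for Theorem \ref{thm:gauss}. We include it because it follows at once from our coupling.
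(2.) No regularity is required of $B$ beyond the above. For instance, it may be a projection.
\end{remark}

\section{Preliminaries}\label{sec:prelim}

From now on $A$ and $B$ are diagonal, which is no loss of generality.

\begin{proposition}[\cite{BB}]\label{prop:sub}
Let $\mu,\nu$ be probability measures on $\R$. For every $z\in\C^+$ the system
\begin{equation}\label{sub}
m_\mu(\omega_\mu)=m_\nu(\omega_\nu)=-\frac1{\omega_\mu+\omega_\nu-z}
\end{equation}
has exactly one solution in $\C^+\times\C^+$. It is analytic in $z$, both components have imaginary part at least $\im z$ and are asymptotic to $z$ at $\ii\infty$, and the common value in \eqref{sub} is $m_{\mu\boxplus\nu}(z)$.
\end{proposition}

Fix a frame and write $z=E+\eps$. For $(\mu_A,\mu_B)$, denote the unknowns in \eqref{sub} by $\omega_A,\omega_B$, and define $x,y$ by $\phi(\omega_A-\eps)=1/x$ and $\phi(E-\omega_B)=y$. With $\fa_\eps=\phi(A-\eps)$, the system \eqref{sub} becomes
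\begin{equation}\label{subframe}
\Big\langle\frac{\fa_\eps-y}{1-x\fa_\eps}\Big\rangle=0,\qquad\Big\langle\frac{\fb-x}{1-y\fb}\Big\rangle=0 .
\end{equation}
Indeed, a M\"obius map is determined up to a factor by its zero and its pole. Hence the two matrices in \eqref{subframe} are multiples of $1+F(A-\omega_A)^{-1}$ and $1+F(B-\omega_B)^{-1}$, where $F=\omega_A+\omega_B-z$.

Suppose now that $A$, $Y$, $\ell_1(A)^{-1}$ and $\ell_2(Y)^{-1}$ are bounded, that $\alpha_1=\beta_1=0$ and $\beta_2=1$, and that $\eps,x,y$ are small. The second equation in \eqref{subframe} defines $y$ as a real analytic function of $x$. The two equations read
\begin{align*}
y&=-\varpi\eps+\alpha_2x+\alpha_3x^2+(\alpha_4-\alpha_2^2)x^3+O(|\eps x|+|\eps|^2+|x|^4),\\
y&=x-\beta_3x^2+(1+2\beta_3^2-\beta_4)x^3+O(|x|^4).
\end{align*}
They are therefore equivalent to the single analytic equation
\begin{equation}\label{cubic}
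\varpi\eps=-\gamma x+\chi x^2+Kx^3+O\big(|\gamma x^3|+|\eps x|+|\eps|^2+|x|^4\big).
\end{equation}
Moreover,
\begin{equation}\label{mlocal}
m_{\mu_A}(\omega_A)=\Big\langle\frac{\ell_1'-x\ell_2'}{(\ell_1-x\ell_2)(A-\eps)}\Big\rangle=m_0-\varpi x+O(|\eps|+|x|^2).
\end{equation}
The map $\phi$ preserves $\C^+$. So if $\im\eps>0$, a small solution of \eqref{cubic} with $\im x<0$ gives $\omega_A,\omega_B\in\C^+$. By uniqueness, \eqref{mlocal} then equals $m_{\mu_A\boxplus\mu_B}(z)$. All of this applies equally to $\mu,\nu$.

\begin{proof}[Proof of Proposition \ref{prop:normal}]
(1) The points $\omega_\mu(E_0)$ and $E_0-\omega_\nu(E_0)$ of $\R\cup\{\infty\}$ are distinct. If both are finite, this follows from \eqref{sub}. If $\omega_\mu\to\infty$, then $\omega_\nu-z=-1/m_\mu(\omega_\mu)-\omega_\mu$ stays bounded, and symmetrically. Choose a frame in which $\ell_1$ vanishes at the first point and $\ell_2$ at the second, a constant being said to vanish at $\infty$. Then $x,y\to0$ as $z\to E_0$, and \eqref{subframe} gives $\alpha_1=\beta_1=0$. Replacing the frame by $(\ell_1/c,c\ell_2)$, we arrange that $\beta_2=1$.

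If $\gamma\ne0$, the unique small solution of \eqref{cubic} is real for real $\eps$. If $\gamma=0\ne\chi$, both small solutions are real when $\chi\eps>0$. In either case $\mu\boxplus\nu$ gives no mass to an interval ending at $E_0$, contrary to our assumption. Hence $\gamma=\chi=0$. We then have
\[
K=\|\fa^2-\alpha_3\fa-1\|_2^2+\|\fb^2-\beta_3\fb-1\|_2^2>0,
\]
because $\fa$ takes at least three values. This is the Cauchy--Schwarz step of \cite{Mor}. Finally, $Kx^3\sim\varpi\eps$ with $\im x\le0$, and \eqref{mlocal} gives the asymptotics of the density.

(2) A small change of energy and frame replaces $(\fa,\fb)$ by
\[
\Big(e^{h}\frac{\fa_\eps-y}{1-x\fa_\eps},\ e^{-h}\frac{\fb-x}{1-y\fb}\Big),\qquad \eps,x,y,h\in\R .
\]
For $\mu,\nu$, the differentials of $\beta_1$, $\alpha_1$ and $\beta_2$ at the origin are $y-x$, $x-y-\varpi\eps$ and $2(\beta_3y-h)$. Where these three vanish, the differential of $\chi$ is $3Kx$. So the map $(\eps,x,y,h)\mapsto(\alpha_1,\beta_1,\beta_2,\chi)$ has an invertible Jacobian. The corresponding map for $(\mu_A,\mu_B)$ differs from it in $C^1$ by $O(W_1(\mu_A,\mu)+W_1(\mu_B,\nu))$. The inverse function theorem gives the claim.
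\end{proof}

We will use the following standard facts. Let $g$ be a standard Gaussian vector in $\R^N$.

(F1) For a positive definite matrix $Q$, the law $\PP_Q$ of $Q^{-1/2}g/|Q^{-1/2}g|$ has density $(\det Q)^{1/2}(u^TQu)^{-N/2}$ with respect to the uniform probability measure $du$ on the sphere.

(F2) We have $\PP\big(|\sum c_j(g_j^2-1)|>s(\sum c_j^2)^{1/2}\big)\le Ce^{-cs}$. If all $c_j\ge0$, then $\PP(\sum c_jg_j^2\le\frac12\sum c_j)\le\exp(-c(\sum c_j)^2/\sum c_j^2)$.

(F3) We use Gaussian concentration and the Hoffman--Wielandt inequality \cite{AGZ}. In particular, w.o.p.\ $\|G\|\le3$, and the first four moments of $\mu_G$ are within $(\log N)^2/N$ of those of the semicircle law.

(F4) Let $P_z$ be the Poisson measure of $z\in\C^+$ on $\R$. For $\im w\le0$ we have $\log|z-w|=\int\log|\lambda-w|\,P_z(d\lambda)$. For a random function $f$, H\"older's inequality gives $\E\exp\int f\,dP_z\le\exp\int\log\E e^{f}\,dP_z$.

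\section{Moments of the characteristic polynomial}\label{sec:det}

In this section and the next we put
\[
T=A-OYO^T=H-E,\qquad\eta=N^{-5},\qquad\Theta=T^2+\eta^2,\qquad Z=|\det\ell_1(A)\det\ell_2(Y)|,
\]
and we only use frames with $Z\ne0$. The Wronskian condition gives
\begin{equation}\label{factor}
T=-\ell_1(A)\,(1-\fa O\fb O^T)\,\ell_2(OYO^T).
\end{equation}
For $z\in\C^2\setminus\{0\}$ and a positive $2\times2$ matrix $X$ of determinant one, define
\[
f_\fa(z,X)=\av{\log|z_1+z_2\fa|^2}-\log z^*Xz,\qquad f_\fb(z,X)=\av{\log|z_1\fb+z_2|^2}-\log z^*Xz .
\]
Let $V_\fa(X)$ and $V_\fb(X)$ be their maxima over $z$, and let $V=V_\fa+V_\fb$. These definitions also make sense for complex frames whose Wronskian has modulus one. If $X$ is regarded as a Hermitian form on the space of affine functions $z_1\ell_1+z_2\ell_2$, then $Z^2e^{NV(X)}$ does not depend on the frame.

\begin{lemma}\label{lem:convex}
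Let $S$ be Hermitian with trace zero. Then $V_\fa(e^{RS})$ and $V_\fb(e^{RS})$ are convex in $R\in\R$. If $\av\fb=0$ and $\av{|\fb|^2}\le1$, then $V_\fb(I)=0$ and $V_\fb(e^{RS})\ge-RS_{22}$. The same holds for $\fa$, with $S_{11}$ in place of $S_{22}$.
\end{lemma}

\begin{proof}
For any $\theta\in\C$ with $\re\theta=R$, the number $e^{NV_\fb(e^{RS})/2}$ is the maximum of $|\det(\zeta_1\fb+\zeta_2)|$ over $\zeta=e^{-\theta S/2}z$ with $|z|=1$. For each $z$, this determinant is entire in $\theta$ and bounded on vertical strips. Convexity follows from the three lines theorem. Jensen's inequality gives $V_\fb(I)\le0$, and $z=(0,1)$ gives $V_\fb(e^{RS})\ge-RS_{22}+O(R^2)$. By convexity, the error term can be dropped.
\end{proof}

\begin{lemma}\label{lem:second}
For every real $X$ we have $\E(\det T)^2\le CN^8Z^2e^{NV(X)}$.
\end{lemma}

\begin{proof}
After a real change of frame we may assume $X=I$. A generic rotation of the frame ensures $Z\ne0$. Let $e_k$ be the elementary symmetric polynomials. For $0\le l\le k\le N$ put $j=k-l$ and $s_{k,l}=e_ke_l-e_{k+1}e_{l-1}$. This is the Schur polynomial with two columns of lengths $k$ and $l$. Let $J_{k,l}$ be the monic zonal polynomial of the same shape. The dual Cauchy identities for Schur and Jack polynomials \cite[I.4, VI.5, VI.10]{Mac} give
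\[
\det(1+y_1M)\det(1+y_2M)=\sum_{k,l} s_{k,l}(M)\,h_{k,l}=\sum_{k,l} J_{k,l}(M)\,p_{k,l},
\]
where
\[
h_{k,l}=(y_1y_2)^l\sum_{i=0}^jy_1^iy_2^{j-i},\qquad p_{k,l}=\frac{(y_1y_2)^l}{j+1}\sum_{i=0}^j(i+1)(j-i+1)y_1^iy_2^{j-i}.
\]
We have $h_{k,l}=p_{k,l}-\frac{j-1}{j+1}p_{k-1,l+1}$, the last term being absent if $j<2$. Hence $J_{k,l}=s_{k,l}-\frac{j+1}{j+3}s_{k+1,l-1}$. Using $s_{k,l}(I)=\frac{j+1}{N+1}\binom{N+1}{k+1}\binom{N+1}l$ twice, we find
\[
J_{k,l}(I)=\frac{(j+1)(j+2)}{(N+1)(N+2)}\binom{N+2}{k+2}\binom{N+2}l\ge\frac1{(N+2)^2}\binom Nk\binom Nl .
\]

By Parseval's identity, $e_k(\fa)^2q^k(1-q)^{N-k}\le e^{NV_\fa(I)}$ for $0\le q\le1$. The choice $q=k/N$ gives $e_k(\fa)^2\le(N+1)\binom Nke^{NV_\fa(I)}$. Since binomial coefficients are log-concave,
\[
|J_{k,l}(\fa)|\le4(N+1)\binom Nk^{1/2}\binom Nl^{1/2}e^{NV_\fa(I)},
\]
and similarly for $\fb$. Finally, $\E J_{k,l}(\fa O\fb O^T)=J_{k,l}(\fa)J_{k,l}(\fb)/J_{k,l}(I)$ by \cite[Theorem 7.2.5]{Mui}. This is a polynomial identity, so it holds for all symmetric matrices. We take $y_1=y_2=-1$, for which $|p_{k,l}|\le CN^2$, sum over $k,l$, and use \eqref{factor}.
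\end{proof}

We turn to the negative moment. Fix a real frame, and let $\Xi\ge N$ bound its coefficients as well as $\|A\|$ and $\|Y\|$. For a unit vector $u\in\R^N$ define the $2\times2$ matrices
\[
\mathsf G_A(u)=\big(u^T\ell_i(A)\ell_j(A)u+\eta^2\ell_i'\ell_j'\big)_{i,j},\qquad X(u)=\mathsf G_A(u)/\sqrt{\det\mathsf G_A(u)} .
\]
We have $\det\mathsf G_A\ge\eta^2$, so $\|X(u)\|\le\Xi^C$. We may therefore partition the sphere into at most $\Xi^C$ measurable \emph{cells}, each with a real \emph{label} $X$ of determinant one, such that $X(u)\le(1+1/N)X$ on the cell.

\begin{lemma}\label{lem:neg}
Let $\mathcal A$ be a measurable subset of a cell with label $X$. If $z\in\C^2$ is such that $Q=|z_1\ell_1(A)+z_2\ell_2(A)|^2$ is invertible, then
\begin{equation}\label{master}
Z\,\E\int_{\mathcal A}(u^T\Theta u)^{-N/2}du\le\Xi^C\,e^{-\frac N2(f_\fa(z,X)+V_\fb(X))}\,\PP_Q(\mathcal A).
\end{equation}
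In particular, $\E(\det\Theta)^{-1/2}\le\Xi^CZ^{-1}e^{-\frac N2\inf V}$.
\end{lemma}

\begin{proof}
Fix $u$. The vector $v=O^Tu$ is uniform on the sphere. Write $Au=au+\Delta_Aw$ and $OYv=bu+\Delta_Yw'$, with $\Delta_A,\Delta_Y\ge0$ and unit vectors $w,w'\perp u$. Then $b$ and $\Delta_Y$ are functions of $v$. Given $v$, the vector $w'$ is uniform on the unit sphere of $u^\perp$. Define $p>q\ge0$ by
\[
p^2+q^2=P:=(a-b)^2+\Delta_A^2+\Delta_Y^2+\eta^2,\qquad pq=\Delta_A\Delta_Y .
\]
Then $u^T\Theta u=|pw'-qw|^2\ge(p-q)^2\ge\eta^2$. The Poisson kernel of the unit ball of $u^\perp$ has integral one, so the conditional mean of $|pw'-qw|^{1-N}$ is $p^{1-N}(1-q^2/p^2)^{-1}$. Hence
\begin{equation}\label{poisson}
\E\big[(u^T\Theta u)^{-N/2}\,\big|\,v\big]\le\eta^{-2}p^{2-N}\le\Xi^Cp^{-N}.
\end{equation}

Let $\mathsf G_Y$ be the Gram matrix of $\ell_1(Y)v,\ell_2(Y)v$, and put $\Delta^2=\Delta_A^2+\eta^2$. A computation in the frame $(1,x)$ shows that $\det\mathsf G_A=\Delta^2$, and that the eigenvalues of $\Delta^2\mathsf G_A^{-1}\mathsf G_Y$ are the roots of $s^2-Ps+\Delta^2\Delta_Y^2$. The larger root lies between $\Delta^2$ and $p^2$. Therefore
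\begin{equation}\label{gram}
p\ge\Delta,\qquad\mathsf G_A=\Delta X(u),\qquad\mathsf G_Y\le p^2\Delta^{-1}X(u).
\end{equation}
Let $\tilde z$ maximize $f_\fb(\cdot,X)$, and put $\tilde Q=|\tilde z_1\ell_1(Y)+\tilde z_2\ell_2(Y)|^2$. On the cell, \eqref{gram} gives
\[
(u^TQu)(v^T\tilde Qv)\le(1+1/N)^2p^2\,(z^*Xz)(\tilde z^*X\tilde z).
\]
We insert this bound on $p^{-2}$ into \eqref{poisson} and integrate over $u$ and $v$ using (F1). This proves \eqref{master}. For the last claim, let $z$ maximize $f_\fa(\cdot,X)$, sum over the cells, and use (F1) for $\Theta$.
\end{proof}

The two bounds match, which yields a local law.

\begin{proposition}\label{prop:law}
Let $A,B$ be non-scalar matrices of bounded norm. Then w.o.p., for all $z$ with $|z|\le N$ and $\im z\ge1/N$,
\[
\big|\av{(H-z)^{-1}}-m_{\mu_A\boxplus\mu_B}(z)\big|\le\frac{C(\log N)^2}{N\im z}.
\]
\end{proposition}

\begin{proof}
Let $\Phi(z)=\int\log|x-z|\,d(\mu_A\boxplus\mu_B)$ and $F=\omega_A+\omega_B-z$. Differentiating and comparing at $\ii\infty$ shows that
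\[
\Phi(z)=\av{\log|A-\omega_A|}+\av{\log|B-\omega_B|}-\log|F| .
\]
By \eqref{sub}, the matrices $1+F(A-\omega_A)^{-1}$ and $1+F(B-\omega_B)^{-1}$ have trace zero. Their squared $\|\cdot\|_2$-norms are $\im F/\im\omega_A-1$ and $\im F/\im\omega_B-1$, whose product is at most one.

For almost every real $E$, the functions $\omega_A,\omega_B,F$ have finite boundary values with $F\ne0$. Then $\omega_A\notin\spec A$ and $\omega_B\notin\spec B$. Take the complex frame with $\ell_1$ proportional to $x-\omega_A$ and $\ell_2$ proportional to $x-E+\omega_B$. Normalize it so that its Wronskian has modulus one and $\av{|\fa|^2}=1$. Then
\[
Z=e^{N\Phi(E)},\qquad\av\fa=\av\fb=0,\qquad\av{|\fb|^2}\le1 .
\]
By Lemma \ref{lem:convex}, $\min V=V(I)=0$. The form $I$ is $\psi\mapsto\av{|\psi(A)|^2|\ell_1(A)|^{-2}}$, which is real in any real frame. Lemmas \ref{lem:second} and \ref{lem:neg} thus give
\[
\E|\det(H-E)|^2\le CN^8e^{2N\Phi(E)},\qquad\E|\det(H-E-\ii\eta)|^{-1}\le(N+|E|)^Ce^{-N\Phi(E)} .
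\]

Put $h(z)=\log|\det(H-z)|-N\Phi(z)$. On the set $|z|\le2N$, $\im z\ge1/(2N)$, a shift by $\ii\eta$ changes $\log|\det(H-z)|$ by at most one. So (F4) yields $\E e^{2h(z)}+\E e^{-h(z)}\le N^C$ there. By Markov's inequality and a polynomially fine net, w.o.p.\ $|h|\le(\log N)^2$ on this set. The gradient estimate for the harmonic function $h$ completes the proof.
\end{proof}

\section{Stability of the eigenvalues near a cusp}\label{sec:stab}

We need two regimes. In the first, $\fa$ is bounded. In the second, its variance is carried by a small number of large entries.

\begin{definition}
Fix $C_0$. Let $\kappa\ge1$, and suppose that $d:=N/\kappa^2\ge N^{1/C_0}$. The pair $(A,Y)$ is \emph{$\kappa$-admissible} in a frame with coefficients bounded by $C_0$ if $\beta_1=0$, $\beta_2=1$,
\[
\|Y\|+\|\ell_2(Y)^{-1}\|\le C_0,\quad\|A\|\le N^{C_0},\quad\|\fa\|+\|\ell_1(A)^{-1}\|\le C_0\kappa,\quad C_0^{-1}\le\varpi\le C_0,
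\]
and
\begin{equation}\label{CS}
\|p\fa+q(\fa^2-1)\|_2^2\ge C_0^{-1}(p^2+\kappa^2q^2)\qquad\text{for all }p,q\in\R .
\end{equation}
\end{definition}

Condition \eqref{CS} is a quantitative form of the Cauchy--Schwarz inequality behind $K>0$. Constants in this section may depend on $C_0$. We have $\fa_\lambda-\fa=-\lambda\ell_1(A)^{-1}\ell_1(A-\lambda)^{-1}$. So for $\kappa|\lambda|$ small, the pair $(A-\lambda,Y)$ is again admissible, with constant $2C_0$, and
\begin{equation}\label{shift}
|\av{\fa_\lambda-\fa}|\le C|\lambda|,\qquad\|\fa_\lambda-\fa\|_2\le C\kappa|\lambda| .
\end{equation}

We parametrize real $X$ by
\[
X=e^{RS},\qquad S=\begin{pmatrix}\cos\varphi&\sin\varphi\\ \sin\varphi&-\cos\varphi\end{pmatrix},\qquad R\ge0,\qquad\rho=R\sin\varphi .
\]
For a small constant $R_0$, let $\mathcal B=\{X:R\le R_0,\ \kappa|\rho|\le R_0\}$.

\begin{lemma}\label{lem:V}
There are $R_0,c_0>0$ such that the following holds for every admissible pair with $\kappa|\alpha_1|+|\gamma|\le c_0$.
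\begin{enumerate}
\item $V(I)\le C(\alpha_1^2+\kappa^{-2}\gamma_-^2)$.
\item For $X\in\mathcal B$ there is $x\in\C$ with $|x|\le|\rho|$ and $\|x\fa\|\le1/2$ such that
\[
f_\fa((1,-x),X)+V_\fb(X)\ge c\kappa^2\rho^4-C|\alpha_1\rho|-C\gamma_-\rho^2 .
\]
\item For real $X\notin\mathcal B$, we have $V(X)\ge c\kappa^{-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Lemma \ref{lem:convex}, $V_\fb(I)=0$. For $|z|=1$ write $|z_1+z_2\fa|^2=1+U$, where $U=p\fa+q(\fa^2-1)$, $q=|z_2|^2$ and $|p|\le2\sqrt q$. With $h=\max(1,\kappa^2q)$ we have $\|U\|\le Ch$, and hence $\log(1+U)\le U-cU^2/h$. By \eqref{CS},
\[
f_\fa(z,I)\le p\alpha_1+q\gamma_--c(p^2+\kappa^2q^2)/h .
\]
If $h=1$, this is at most $C(\alpha_1^2+\kappa^{-2}\gamma_-^2)$. Otherwise it is at most $q(C\kappa^2\alpha_1^2+\gamma_--c)\le0$.

(2) Abbreviate $\mathsf c=\cos\varphi$ and $\mathsf s=\sin\varphi$. Choose a small $w$ with $\arg w=\pi/6$ such that $\theta=2\operatorname{artanh}w$ has real part $R$. Then $|w|=(1+O(R^2))R/\sqrt3$. The vector
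\[
z=e^{-\theta S/2}(1,0)^T=\cosh(\theta/2)\,(1-\mathsf cw,\,-\mathsf sw)^T
\]
satisfies $z^*Xz=1$. It is proportional to $(1,-x)$ with $x=\mathsf sw/(1-\mathsf cw)$, and $x$ obeys the stated bounds if $R_0$ is small. Lemma \ref{lem:convex} gives $V_\fb(X)\ge R\mathsf c$. So the quantity to be bounded is at least the real part of $2\log z_1+\mathsf c\theta+2\av{\log(1-x\fa)}$. We expand
\begin{align*}
2\log z_1+\mathsf c\theta&=\mathsf s^2\big(w^2+\tfrac23\mathsf cw^3+\tfrac12(1+\mathsf c^2)w^4+O(|w|^5)\big),\\
2\av{\log(1-x\fa)}&=-2\alpha_1x+\gamma x^2-x^2-\tfrac23\alpha_3x^3-\tfrac12\alpha_4x^4+O(\kappa^3|x|^5).
\end{align*}
Since $|\alpha_k|\le C\kappa^{k-2}$ for $k=3,4$, the sum equals
\[
-2\alpha_1x+\gamma x^2+bw^3-\tfrac12\mathsf s^2\mathsf Qw^4+O\big(R_0\mathsf s^2(1+\kappa^2\mathsf s^2)|w|^4\big),
\]
where $b$ is real and
\[
\mathsf Q=4\mathsf c^2+4\alpha_3\mathsf c\mathsf s+(\alpha_4-1)\mathsf s^2=\|2\mathsf c\fa+\mathsf s(\fa^2-1)\|_2^2+O(c_0)\ge c(1+\kappa^2\mathsf s^2).
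\]
The last inequality is \eqref{CS}. Now $\re w^3=0$, $\re w^4=-|w|^4/2$ and $0\le\re x^2\le\rho^2$. This proves (2).

(3) Consider first a boundary point of $\mathcal B$, and let $s_0<R_0$ be a small constant. If $\kappa|\rho|\ge s_0$, then (2) gives $V\ge c\kappa^{-2}$, provided $c_0$ is small in terms of $s_0$. Otherwise $R=R_0$ and $|\rho|<s_0/\kappa$. Then $X_{11}X_{22}\le1+4\rho^2$, and one of $X_{11},X_{22}$ exceeds the other by a factor at least $e^{R_0}$.

Suppose that $X_{11}$ is the larger one. We test $V_\fa$ with $(1,\ii y/\kappa)$, where $y$ is real, and $V_\fb$ with $(0,1)$. This gives
\[
V(X)\ge-4\rho^2+\kappa^{-2}\big(y^2(\alpha_2-e^{-R_0})-Cy^4\big)\ge c\kappa^{-2},
\]
if we choose first $y$ and then $s_0$ small. If $X_{22}$ is the larger one, we use $(1,0)$ and $(\ii y,1)$ instead.

Thus $V\ge c\kappa^{-2}$ on $\partial\mathcal B$. For small $c_0$ this lower bound exceeds $V(I)$, by (1). Convexity in $R$ extends it to the complement of $\mathcal B$.
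\end{proof}

\begin{corollary}\label{cor:det}
If $(A,Y)$ is admissible and $\kappa|\alpha_1|+|\gamma|=o(1)$, then w.o.p.
\[
(\det\Theta)^{1/2}\le Z\exp\big(Cd(\kappa^2\alpha_1^2+\gamma_-^2)+(\log N)^2\big).
\]
\end{corollary}

\begin{proof}
For $|\lambda|\le N^{-2}$, Lemmas \ref{lem:second} and \ref{lem:V}(1) together with \eqref{shift} give
\[
\E\det(T-\lambda)^2\le N^CZ^2e^{Cd(\kappa^2\alpha_1^2+\gamma_-^2)}.
\]
The remaining $\lambda$ have $P_{\ii\eta}$-measure at most $N^{-3}$. For them we use the bounds $\log|\det(T-\lambda)|\le CN\log(N+|\lambda|)$ and $|\log Z|\le CN\log N$. By (F4), the displayed estimate then also holds for $\E\det\Theta=\E|\det(T-\ii\eta)|^2$. We conclude by Markov's inequality.
\end{proof}

The next proposition is the main step of the paper. The number $\mathsf u=\kappa^{-1}d^{-3/4}$ is the eigenvalue spacing at the cusp. Note that $\mathsf u\ge N^{-3/4}$.

\begin{proposition}\label{prop:stab}
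Fix $\sigma\in(0,1/100]$. Let $(A_0,Y)$ and $(A_1,Y)$ be $\kappa$-admissible in the same frame, and suppose that the diagonal matrix $\ell_1(A_0)\ell_1(A_1)$ is positive. Put $\fa_i=\phi(A_i)$ and $D=\fa_1-\fa_0$. Assume that $\av{\fa_0}=0$, that $|1-\av{\fa_0^2}|\le C_0d^{-1/2}$, and that
\[
\|D\|_2\le d^{-1/4-7\sigma},\qquad|\av D|\le\mathsf u\,d^{-7\sigma},\qquad|\av{\fa_1^2-\fa_0^2}|\le d^{-1/2-7\sigma}.
\]
Then w.o.p.\ the spectra of $\mathsf u^{-1}(A_0-OYO^T)$ and $\mathsf u^{-1}(A_1-OYO^T)$ are $d^{-\sigma}$-close.
\end{proposition}

\begin{proof}
For $0\le s\le1$ define $\fa_s=\fa_0+sD$, $A_s=\phi^{-1}(\fa_s)$ and $T_s=A_s-OYO^T$. By the sign condition, each entry of $A_s$ lies between the corresponding entries of $A_0$ and $A_1$. The matrix $\ell_1(A_s)^{-1}=\ell_2'-\ell_1'\fa_s$ is affine in $s$, and \eqref{CS} survives because $\|D\|_2=o(1)$. So $(A_s,Y)$ is admissible with a larger constant. Moreover,
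\[
\dot A_s=\ell_1(A_s)^2D,\qquad\av{D\fa_s}=\tfrac12\av{\fa_1^2-\fa_0^2}+(s-\tfrac12)\|D\|_2^2=O(d^{-1/2-7\sigma}).
\]

Fix $s$ and $|\lambda|\le2d^\sigma\mathsf u$. We apply the preceding results to $(A_s-\lambda,Y)$, so that $\Theta=(T_s-\lambda)^2+\eta^2$. Put $\Gamma=d^{-1/4+\sigma}$. By \eqref{shift}, this pair has $\kappa|\alpha_1|\le\Gamma^3$ and $|\gamma|\le\Gamma^2$. By Corollary \ref{cor:det}, the event $\Omega=\{(\det\Theta)^{1/2}\le Ze^{C_1d^{4\sigma}}\}$ holds w.o.p. Let
\[
\mathcal A=\{u:|u^T\dot A_su|>\mathsf v\},\qquad\mathsf v=C_2\,\mathsf u\,d^{-2\sigma},
\]
with $C_2$ large. We claim that
\begin{equation}\label{QUE}
\E\big[\mathbf 1_\Omega\,\PP_\Theta(\mathcal A)\big]\le e^{-d^{4\sigma}}.
\end{equation}

By (F1), the left side is at most $e^{C_1d^{4\sigma}}$ times the sum over the cells of the left side of \eqref{master}, with $\mathcal A$ intersected with the cell. By Lemma \ref{lem:V}(3), the cells with $X\notin\mathcal B$ contribute at most $N^Ce^{-cd}$ to this sum. By Lemma \ref{lem:V}(2), those with $X\in\mathcal B$ and $\kappa|\rho|\ge M\Gamma$ contribute at most $N^C\exp(-cM^4d^{4\sigma})$. We fix the constant $M$ so large that this is negligible. Each remaining cell contributes at most $N^Ce^{Cd^{4\sigma}}\PP_Q(\mathcal A)$, where
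\[
Q=\ell_1(A_s-\lambda)^2\,|1-x\phi(A_s-\lambda)|^2,\qquad|x|\le M\Gamma/\kappa .
\]
Under $\PP_Q$, the variable $u^T\dot A_su$ has the law of $g^TQ^{-1}\dot A_sg/g^TQ^{-1}g$. We have $\av{Q^{-1}}\ge c$ and $\av{Q^{-2}}\le C\kappa^2$. So by (F2), the denominator is at least $cN$, except with probability $e^{-cd}$. For the numerator, \eqref{shift} and $\|\fa_s^2\|_2\le C\kappa$ give
\[
Q^{-1}\dot A_s=D\big(1+2(\re x)\fa_s+\mathsf r\big),\qquad\|\mathsf r\|_2\le C\Gamma^2/\kappa .
\]
Hence $|\av{Q^{-1}\dot A_s}|\le C\mathsf ud^{-5\sigma}$. Also $\|Q^{-1}\dot A_s\|_2\le C\|D\|_2$. By (F2), the numerator divided by $N$ deviates from its mean by at most $Cd^{5\sigma}N^{-1/2}\|D\|_2\le C\mathsf ud^{-2\sigma}$, except with probability $Ce^{-cd^{5\sigma}}$. Thus $\PP_Q(\mathcal A)\le Ce^{-cd^{5\sigma}}$, and \eqref{QUE} follows.

By \eqref{QUE} and Markov's inequality, w.o.p.\ $\PP_\Theta(\mathcal A)\le e^{-d^\sigma}$. Write $\Tr\Theta^{-1}\dot A_s$ as the mean over $g$ of $|\Theta^{-1/2}g|^2\,u^T\dot A_su$, where $u$ is the direction of $\Theta^{-1/2}g$. On $\mathcal A$ we use the Cauchy--Schwarz inequality and $\|\dot A_s\|\le N^C$. We obtain, w.o.p.,
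\begin{equation}\label{speed}
|\Tr\Theta^{-1}\dot A_s|\le3\mathsf v\Tr\Theta^{-1},
\end{equation}
even with $2$ in place of $3$. The ratio of the two traces is $N^C$-Lipschitz in $(s,\lambda)$. By a net argument, \eqref{speed} holds w.o.p.\ for all $s$ and all $|\lambda|\le2d^\sigma\mathsf u$ simultaneously.

Finally, let $\mathsf n_s(\lambda)=\pi^{-1}\Tr\operatorname{arccot}((T_s-\lambda)/\eta)$, where $\operatorname{arccot}$ takes values in $(0,\pi)$. Inequality \eqref{speed} says that $|\partial_s\mathsf n_s|\le3\mathsf v\,\partial_\lambda\mathsf n_s$. Therefore
\[
\mathsf n_0(\lambda-3\mathsf v)\le\mathsf n_1(\lambda)\le\mathsf n_0(\lambda+3\mathsf v),\qquad|\lambda|\le\tfrac32d^\sigma\mathsf u .
\]
Since $N\eta/\mathsf v\to0$, the counting function $\mathcal N_s$ of $T_s$ satisfies $\mathcal N_s(\lambda-\mathsf v)-\frac14\le\mathsf n_s(\lambda)\le\mathcal N_s(\lambda+\mathsf v)+\frac14$. Counting functions take integer values, so $\mathcal N_0(\lambda-5\mathsf v)\le\mathcal N_1(\lambda)\le\mathcal N_0(\lambda+5\mathsf v)$ for $|\lambda|\le d^\sigma\mathsf u$.
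\end{proof}

The same method shows that a small gap contains no eigenvalues near its center.

\begin{proposition}\label{prop:gap}
Let $(A,Y)$ be $1$-admissible with $\|A\|\le C_0$ and $\alpha_1=0$. Suppose that $N^{-1/2+c}\le\gamma\le N^{-1/3}$ for some $c>0$, and that $|\chi|\le C_0\gamma$. Then for some $c_2>0$, w.o.p.\ $T$ has no eigenvalue in $[-c_2\gamma^{3/2},c_2\gamma^{3/2}]$.
\end{proposition}

\begin{proof}
By a union bound, it suffices to exclude an eigenvalue within distance $\eta$ of a given $\lambda$ in this interval. Replace $A$ by $A-\lambda$. This changes $\gamma$ and $\chi$ by $o(\gamma)$, and we now have $|\alpha_1|\le Cc_2\gamma^{3/2}$. By Corollary \ref{cor:det}, w.o.p.\ $(\det\Theta)^{1/2}\le Ze^{2(\log N)^2}$.

Suppose that $T$ has an eigenvalue in $[-\eta,\eta]$. Under $\PP_\Theta$, the variable $u^T\Theta u$ has the law of $|g|^2/|\Theta^{-1/2}g|^2$. So it is at most $CN\eta^2$ with probability at least $1/2$. In the notation of Lemma \ref{lem:neg}, this forces $|a-b|+|\Delta_A-\Delta_Y|\le C\sqrt N\eta$. Hence it implies the event $\mathcal E=\{\|\mathsf G_A-\mathsf G_Y\|\le1/N\}$, which depends only on $(u,v)$. Since $N\gamma^2$ is at least a positive power of $N$, it remains to prove for each cell that
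\begin{equation}\label{gapclaim}
Z\,\E\int_{\rm cell}\mathbf 1_{\mathcal E}\,(u^T\Theta u)^{-N/2}du\le N^Ce^{-cN\gamma^2}.
\end{equation}

Put $x=c_1\sqrt\gamma$, where $c_1$ is small, and take $c_2$ small in terms of $c_1$. If $X\notin\mathcal B$ or $|\rho|\ge x$, then \eqref{gapclaim} follows from Lemmas \ref{lem:neg} and \ref{lem:V}. Otherwise let
\[
x'=\frac{X_{12}-xX_{22}}{X_{11}-xX_{12}},\qquad\text{so that }|x'|\le5x .
\]
Consider the real vectors $z=(1,-x)$, $z'=(1,-x')$, $\tilde z=(-x,1)$ and $\tilde z'=(-x',1)$. The choice of $x'$ means that $z^TX\tilde z'=0$. Since $\det X=1$, it follows that
\[
(z^TXz')(\tilde z^TX\tilde z')=(1-x^2)(1-x'^2).
\]
The matrices $Q=\ell_1(A)^2(1-x\fa)(1-x'\fa)$ and $\tilde Q=\ell_2(Y)^2(1-x\fb)(1-x'\fb)$ are positive. On the cell we have $X(u)=X+O(1/N)$, and $\Delta\ge c$ because $\Delta X(u)_{11}\ge u^T\ell_1(A)^2u\ge c$. On $\mathcal E$, \eqref{gram} therefore gives
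\[
(u^TQu)(v^T\tilde Qv)\le(1+C/N)\,p^2(1-x^2)(1-x'^2).
\]
By \eqref{poisson} and (F1), the left side of \eqref{gapclaim} is at most $N^Ce^{-\frac N2(\Psi(x)+\Psi(x'))}$, where
\[
\Psi(s)=\av{\log(1-s\fa)}+\av{\log(1-s\fb)}-\log(1-s^2)=-\alpha_1s+\tfrac\gamma2s^2-\tfrac\chi3s^3+O(s^4).
\]
For $|s|\le5x$ we have $\Psi(s)\ge\gamma s^2/4-|\alpha_1s|$. Hence $\Psi(x)+\Psi(x')\ge c\gamma^2$.
\end{proof}

\section{Matrices with a Gaussian component}\label{sec:gauss}

From now on we put
\[
n=N^{\delta/20},\qquad L=(\log N)^3,
\]
and $\tau$ is bounded. For $\zeta\in\C^+$, the equation
\begin{equation}\label{univ}
(1+\tau n^{-1/2})\,\fm-\fm^3=\zeta
\end{equation}
has one root $\fm(\zeta)$ in $\C^+$ and two roots in the lower half-plane. This is clear for imaginary $\zeta$, and no root can cross the real axis. We have $|\fm(\zeta)|\le C(1+|\zeta|)^{1/3}$. The function $\fm$ extends to an odd analytic function on $|\zeta|<1/3$.

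\begin{definition}
A family $\xi=(\xi_j)$ of at most $2N$ real numbers is \emph{regular with center} $s_\xi\in\R$ if $c\le|\xi_j|\le N$ for all $j$, and if $g_\xi(\zeta):=\sum_j(\xi_j-\zeta)^{-1}-s_\xi$ satisfies
\[
|g_\xi(\zeta)-n\fm(\zeta)|\le\frac L{\im\zeta}\qquad\text{for }|\zeta|\le n^2,\ \im\zeta\ge1/n .
\]
For such a family we set
\[
\Pi(\xi)=n^{3/4}\spec\big(\diag\xi+n^{-1/2}W+s_\xi/n\big),
\]
where $W$ is a multiple of a GOE matrix, with off-diagonal entries of variance one.
\end{definition}

\begin{proposition}\label{prop:regular}
Let $(A,Y)$ be $1$-admissible, of dimension $N'\in[N,2N]$, with $\|A\|\le C_0$ and $\alpha_1=0$. Let $\varpi_*,K_*$ be bounded above and below by positive constants, and put
\[
\fc_*=\varpi_*K_*^{-1/4},\qquad t=\fc_*^{-2}\sqrt{n/N'},\qquad r=\fc_*^2t^{3/2}.
\]
Suppose that
\[
\gamma=\varpi_*^2t\big(1+\tau n^{-1/2}+O(N^{-\delta})\big),\qquad|\varpi-\varpi_*|+|K-K_*|+|\chi|\le Ct .
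\]
Then w.o.p.\ $\xi=\spec(T/r)$ is regular with center $N'rm_0$. If $G$ is an independent GOE matrix, then conditionally on such a $T$, the multiset $\fc_*N'^{3/4}\spec(T+tm_0+\sqrt tG)$ has the law of $\Pi(\xi)$.
\end{proposition}

\begin{proof}
The bounds on $|\xi_j|$ follow from Proposition \ref{prop:gap} and $\|T\|\le C$. Let $|\zeta|\le n^2$ and $\im\zeta\ge1/n$. Substitute $\eps=r\zeta$ and $x=-rw/(t\varpi_*)$ in \eqref{cubic}. Since $t^{1/2}\le N^{-\delta}$, for $|w|\le Cn^{2/3}$ the equation becomes
\[
(1+\tau n^{-1/2})w-w^3=\zeta+O(N^{-\delta}n^3),\qquad N^{-\delta}n^3=n^{-17}.
\]
Taking imaginary parts in \eqref{univ} shows that $\im\fm(\zeta)\ge n^{-3}$. So on the circle $|w-\fm(\zeta)|=n^{-4}$, the unperturbed cubic has modulus at least $n^{-10}/4$. By Rouch\'e's theorem there is a solution inside this circle, and it has $\im x<0$. By \eqref{mlocal} and $n=N'r^2/t$,
\[
N'r\,m_{\mu_A\boxplus\mu_B}(E+r\zeta)=N'rm_0+n\fm(\zeta)+O(n^{-3}).
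\]
Regularity now follows from Proposition \ref{prop:law}. The last claim is a rescaling, because $\sqrt{t/N'}=rn^{-1/2}$, $tm_0=rs_\xi/n$ and $\fc_*N'^{3/4}r=n^{3/4}$.
\end{proof}

\begin{lemma}\label{lem:match}
Let $\xi,\xi'$ be regular.
\begin{enumerate}
\item We have $\sum\xi_j^{-1}=s_\xi+O(L)$ and $\sum\xi_j^{-3}=O(L)$. Moreover, $\sum\xi_j^{-2}=n(1+\tau n^{-1/2})^{-1}+O(L)$ and $\sum\xi_j^{-4}=n(1+o(1))$.
\item Let $u_1\ge u_2\ge\dots$ be the reciprocals of the positive entries of $\xi$, followed by zeros, and define $u_j'$ likewise. Then $\sum(u_j-u_j')^2\le CL\log N$. The same holds for the negative entries.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $c$ be small. The function $q=g_\xi-n\fm$ is analytic on $|\zeta|\le c$ and real on the real axis. Since $\sum\xi_j^{-2}\le C\im g_\xi(\ii)\le Cn$, we have $|q'|\le Cn$ on this disc. Hence $|q|\le CL/|\im\zeta|$ on the whole disc. The maximum principle for $(\zeta^2-c^2)q(\zeta)$ gives $|q|\le CL$ on $|\zeta|\le c/2$. The claims follow from Cauchy's estimates and the Taylor expansion of $\fm$.

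(2) Let $\mathcal M(y)=\#\{j:0<\xi_j\le y\}$, and define $\mathcal M'$ likewise. We use the elementary estimate
\[
\operatorname{arccot}v-\frac v{1+v^2}=\pi\mathbf 1_{v\le0}+O\Big(\frac1{1+v^2}\Big)
\]
at $v=n(\xi_j-y)$ and at $v=n\xi_j$. Summing over $j$ gives Pleijel's formula: with $\zeta_0=\ii/n$ and $\zeta_1=y+\ii/n$,
\[
\pi\mathcal M(y)=\im\int_{\zeta_0}^{\zeta_1}g_\xi\,d\zeta-\frac{\re(g_\xi(\zeta_1)-g_\xi(\zeta_0))}n+O\Big(\frac{\im g_\xi(\zeta_1)+\im g_\xi(\zeta_0)}n\Big).
\]
Let $c\le y\le n^{3/2}$. Subtract the same formula for $\xi'$, and integrate along three sides of the rectangle of height $y$. This yields $|\mathcal M(y)-\mathcal M'(y)|\le C(L\log N+y^{1/3})$. With $u_*=n^{-3/2}$ we get
\[
\sum_j|u_j\vee u_*-u_j'\vee u_*|=\int_{u_*}^{\infty}|\mathcal M(1/u)-\mathcal M'(1/u)|\,du\le CL\log N .
\]
The $u_j,u_j'$ are bounded, so the sum of the squares obeys the same bound. Finally,
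\[
\sum_j(u_j\wedge u_*)^2\le2u_*\im g_\xi(\ii/u_*)\le C(nu_*^{2/3}+Lu_*^2)\le C,
\]
and likewise for $\xi'$. Since $u=u\vee u_*+u\wedge u_*-u_*$, the claim follows.
\end{proof}

\begin{proposition}\label{prop:relax}
If $\xi$ and $\xi'$ are regular, then $\Pi(\xi)\approx\Pi(\xi')$, uniformly over such families.
\end{proposition}

\begin{proof}
We first enlarge both families so that their sizes, their signs and the sums of their reciprocals agree. Let $N_0=N^{10}$, $S=\sum\xi_j^{-1}=O(N)$ and $k_\pm=N_0-\#\{j:\pm\xi_j>0\}$. Add to $\xi$ exactly $k_+$ copies of $k_+/(N^2-S/2)$ and $k_-$ copies of $-k_-/(N^2+S/2)$. The new family $\hat\xi$ has $N_0$ entries of each sign, and $\sum\hat\xi_j^{-1}=0$. The added entries form a diagonal matrix $P$. They have modulus comparable to $N^8$, and $\Tr P^{-1}=-S$, $\Tr P^{-2}=O(N^{-6})$.

Let $\hat M=\diag\hat\xi+n^{-1/2}\hat W$, where $\hat W$ is as $W$ but of size $2N_0$. Split $\hat W$ into blocks according to the old and the new entries. W.o.p.\ $\|\hat W\|\le CN^5$. By (F2), w.o.p.\ every entry of $W_{12}P^{-1}W_{21}+S$ is $O(LN^{-3})$. So for $|\lambda|\le1$, the Schur complement of the new block in $\hat M-\lambda$ is
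\[
\diag\xi+n^{-1/2}W_{11}+S/n-\lambda+O(1/N)
\]
in operator norm. The new block itself has exactly $k_-$ negative eigenvalues. By the additivity of inertia and Lemma \ref{lem:match}(1), we obtain $\Pi(\xi)\approx n^{3/4}\spec\hat M$. The same construction applies to $\xi'$. In both enlarged families we list the positive entries first and the negative entries second, each by increasing modulus.

Put $\kappa=(2N_0/n)^{1/2}$, $A_0=\diag\hat\xi/\kappa$ and $A_1=\diag\hat\xi'/\kappa$. Then $\hat M/\kappa$ has the law of $A_0+OBO^T$, where $B$ is the spectrum of a GOE matrix of size $2N_0$, independent of $O$. We condition on $B$ and normalize it to have mean zero and variance one. By (F3), w.o.p.\ this changes $B$ by $O(L/N_0)$ in norm, which is polynomially smaller than $\mathsf u=\kappa^{-1}n^{-3/4}$.

Take $E=0$ and the frame $(\ell_1,\ell_2)=(x,-1)$. Then $\fb=B$, $\fa_0=-\kappa\diag(\hat\xi^{-1})$ and $d=n$. By Lemma \ref{lem:match}(1),
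\begin{gather*}
\alpha_1=0,\qquad\varpi=\alpha_2=(1+\tau n^{-1/2})^{-1}+O(L/n),\\
\alpha_3=o(\kappa),\qquad\alpha_4=\kappa^2(1+o(1)).
\end{gather*}
The same holds for $A_1$, so both pairs are $\kappa$-admissible. We have $\av D=0$ and $\av{\fa_1^2-\fa_0^2}=O(L/n)$. By Lemma \ref{lem:match}(2),
\[
\|D\|_2^2=\frac1n\sum_j\big(\hat\xi_j^{-1}-\hat\xi_j'^{-1}\big)^2\le\frac{CL\log N}n .
\]
Proposition \ref{prop:stab}, in dimension $2N_0$ and with $\sigma=1/100$, completes the proof.
\end{proof}

\section{Proofs of Theorems \ref{thm:gauss} and \ref{thm:main}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:gauss}]
We may take $\delta=1/5$, although the argument works for any $\delta\in(0,1/5]$. Let $N_1\in[N,2N]$ be even and $t=\sqrt{n/N_1}$. Write the reference matrix as $\Sigma+G'+\sqrt tG$, where $G'$ is $(1-\tau N_1^{-1/2}-t)^{1/2}$ times an independent GOE matrix. By (F3), we may subtract $\av{G'}$ from $G'$ at a negligible cost.

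The spectrum of $\Sigma+G'$ has the law of that of $A+O\Sigma O^T$, where $A$ is the spectrum of $G'$. Take $E=0$ and the frame $(1,x)$. Then $\fa=A$, $\fb=-\Sigma$, $\varpi=1$ and $m_0=0$. By (F3), w.o.p.\ the pair is $1$-admissible, and
\[
\gamma=t\big(1+\tau n^{-1/2}+O(N^{-\delta})\big),\qquad K=1+O(t),\qquad\chi=O(t).
\]
We apply Proposition \ref{prop:regular} with $\varpi_*=K_*=1$. It gives
\begin{equation}\label{reference}
\Pi^G_{N_1,\tau}\approx\Pi(\xi')\quad\text{for a random family $\xi'$ that is regular w.o.p.}
\end{equation}
By Proposition \ref{prop:relax}, any two of the processes $\Pi^G_{N_1,\tau}$ with $N_1\in[N,2N]$ are related by $\approx$.

Now glue these couplings along $N=2^j$. By the Borel--Cantelli lemma, almost surely all but finitely many consecutive configurations are $2^{-cj}$-close. The errors are summable and the windows exhaust $\R$. Hence the configurations converge vaguely to a locally finite point measure $\mathcal P_\tau$. Every other even dimension is coupled in the same way with the preceding power of two.
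\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We use the energy and the frame of Proposition \ref{prop:normal}(2), and we drop the index $N$ except in $\tau_N$ and $\Pi_N$. Order the entries of $A$ increasingly. The pair $(A,Y)$ is $1$-admissible, where \eqref{CS} holds because $\supp\mu$ has at least three points. Put
\[
t=\fc^{-2}\sqrt{n/N},\qquad A'=\phi^{-1}\big((1-\varpi^2t)^{1/2}\fa\big),
\]
so that $\|A'-A\|\le Ct$. We mark the quantities associated with $(A',Y)$ by a prime. Then $\alpha_1'=0$, and $\varpi'-\varpi$, $K'-K$ and $\chi'$ are $O(t)$. Moreover,
\[
\gamma'=\varpi^2t+\gamma(1-\varpi^2t)=\varpi^2t\big(1+\tau n^{-1/2}+O(N^{-\delta})\big),
\]
because $\gamma/(\varpi^2t)=\tau_Nn^{-1/2}$.

Let $G$ be a GOE matrix independent of $O$. For $0\le s\le t$, let $\tilde A_s$ be the diagonal matrix of the ordered eigenvalues of $A'+sm_0'+\sqrt sG$, and put $\tilde A=\tilde A_t$. By the invariance of the Haar measure, the spectrum of $\tilde A+OBO^T$ has the law of that of $A'+OBO^T+tm_0'+\sqrt tG$. Propositions \ref{prop:regular} and \ref{prop:relax}, together with \eqref{reference}, give
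\begin{equation}\label{half}
\fc N^{3/4}\big(\spec(\tilde A+OBO^T)-E\big)\approx\Pi^G_{N_1,\tau}.
\end{equation}
It remains to verify the hypotheses of Proposition \ref{prop:stab} for $A_0=A$ and $A_1=\tilde A$. W.o.p.\ $\|\tilde A-A\|\le C\sqrt t$, which gives admissibility and the sign condition.

\emph{The Hilbert--Schmidt norm.} Write $G=G_0+G_1$, where $G_0$ retains the entries with $|a_i-a_j|\le N^{-1/8}$. By \eqref{spread}, $\E\|G_0\|_2^2\le2N^{-\delta}$. Let $J$ be the antisymmetric matrix with entries $(G_1)_{ij}/(a_i-a_j)$, read as zero where $G_1$ vanishes. Then $[A,J]=G_1$, and Taylor's formula gives
\[
\big\|e^{-\sqrt sJ}Ae^{\sqrt sJ}-A-\sqrt sG_1\big\|_2\le s\|G_1\|_4\|J\|_4 .
\]
By Wick's formula, $\E\|G_1\|_4^4\le C$ and $\E\|J\|_4^4\le CN^{1/2}$. The Hoffman--Wielandt inequality yields, for all $s\le t$,
\begin{equation}\label{HS}
\E\|\tilde A_s-A\|_2\le C\big(\sqrt t\,N^{-\delta/2}+tN^{1/8}\big)\le N^{-1/4-\delta/3}.
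\end{equation}
By Gaussian concentration, w.o.p.\ $\|\tilde A-A\|_2\le2N^{-1/4-\delta/3}$. Hence $\|D\|_2\le CN^{-1/4-\delta/3}$.

\emph{The two moments.} Let $f$ be smooth and compactly supported. For a diagonal matrix $\Lambda=\diag(\lambda_i)$ put
\[
\mathcal Lf(\Lambda)=m_0'\av{f'(\Lambda)}+\frac1{2N^2}\sum_{i,j}\frac{f'(\lambda_i)-f'(\lambda_j)}{\lambda_i-\lambda_j},
\]
where the quotient is $f''(\lambda_i)$ if $\lambda_i=\lambda_j$. It\^o's formula gives $\frac d{ds}\E\av{f(\tilde A_s)}=\E\mathcal Lf(\tilde A_s)+O(1/N)$. The functional $\mathcal Lf$ is Lipschitz for $\|\cdot\|_2$. By \eqref{HS} and Gaussian concentration, w.o.p.
\begin{equation}\label{ito}
\av{f(\tilde A)}=\av{f(A')}+t\,\mathcal Lf(A')+O(N^{-3/4-\delta/4}).
\end{equation}
We apply this to functions that agree with $\phi$ and $\phi^2$ near $\supp\mu$. To compute $\mathcal L$, consider for small $x$
\[
f_x=\log|\ell_1-x\ell_2|=\log|\ell_1|-x\phi-\tfrac12x^2\phi^2+O(x^3).
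\]
The divided difference of $f_x'$ at $\lambda_i,\lambda_j$ equals $-f_x'(\lambda_i)f_x'(\lambda_j)$, and $\av{f_x'(A')}=m_0'-\varpi'x+O(x^2)$. Therefore
\[
\mathcal Lf_x(A')=\tfrac12m_0'^2-\tfrac12\big(\av{f_x'(A')}-m_0'\big)^2=\tfrac12m_0'^2-\tfrac12\varpi'^2x^2+O(x^3).
\]
Comparing coefficients, $\mathcal L\phi(A')=0$ and $\mathcal L\phi^2(A')=\varpi'^2$. We have $\av{\phi(A')}=0$ and $\av{\phi(A')^2}=(1-\varpi^2t)\alpha_2$, with $\alpha_2=1+O(N^{-1/2})$. So \eqref{ito} gives, w.o.p.,
\[
\av D=O(N^{-3/4-\delta/4}),\qquad\av{\phi(\tilde A)^2}-\alpha_2=O(N^{-3/4}).
\]

Conditionally on $G$, Proposition \ref{prop:stab} applies with $\kappa=1$, $d=N$ and $\sigma=\delta/40$. It shows that $\Pi_N$ is related by $\approx$ to the left side of \eqref{half}. Hence $\Pi_N\approx\Pi^G_{N_1,\tau}$. The last statement of the theorem follows from Theorem \ref{thm:gauss}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:jacobi}]
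Assumption \ref{ass:cusp} holds by Remark \ref{rem:jacobi}. The distribution function of $\mu$ is H\"older continuous. So for $h=N^{-1/8}$ and every $x$,
\[
\mu_A([x-h,x+h])\le\mu([x-2h,x+2h])+W_1(\mu_A,\mu)/h\le N^{-\delta}
\]
with a small $\delta>0$. This gives \eqref{spread}. By Proposition \ref{prop:normal}(2), we have $\tau_N=o(N^{-1/4})$, $E_N-E_0=o(N^{-3/4})$ and $\fc_N\to\fc_0$. The claim follows from Theorem \ref{thm:main} with $\tau=0$.
\end{proof}

\end{document}
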